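\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Fbb}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title[Almost all algebraic power series]{Approximation exponents of almost all algebraic power series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Fix a finite field, a degree $d\geq 2$ and $\eps>0$. We prove that all but an exponentially small proportion of the algebraic Laurent series of degree $d$, ordered by height, have irrationality exponent at most $2+\eps$. The same holds for Schmidt's bounds on linear forms and simultaneous approximation in the powers of the series. In even degree a positive proportion of the series have irrationality exponent exactly $2$.
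\end{abstract}
\maketitle

\section{Introduction}

Mahler observed in \cite{Mahler} that Liouville's inequality cannot be improved in characteristic $p$. An irrational Laurent series $\alpha$ that is algebraic of degree $d$ has irrationality exponent $2\leq\mu(\alpha)\leq d$, and $\sum T^{-p^i}$ has both degree and exponent equal to $p$. Thus Roth's theorem is false in this setting. Over a finite field every rational number $\geq2$ is the exponent of some algebraic series, by work of Schmidt \cite{Schmidt} and Thakur \cite{Thakur}. The best understood series are the hyperquadratic ones, for which $\alpha$ is a fractional linear transform of some $\alpha^{p^i}$ with $i\geq1$; see Voloch \cite{Voloch} and de Mathan \cite{deMathan}. For all other series Lasjaunias and de Mathan \cite{LdM}, extending work of Osgood \cite{Osgood}, proved Thue's bound $\mu(\alpha)\leq\lfloor d/2\rfloor+1$.

These results leave open whether the failure of Roth's theorem is the rule or the exception. Kim, Thakur and Voloch \cite{KTV} attach curves to $\alpha$ and bound $\mu(\alpha)$ in terms of the rank of their Kodaira--Spencer maps. Assuming a version of Vojta's conjecture in characteristic $p$, they find that series giving rise to general curves approach Roth's bound. Adamczewski \cite[5.1.2]{Adam} records the question whether $\mu(\alpha)=2$ for almost every algebraic $\alpha$. The unconditional general bounds in the literature known to us grow with $d$. We show here that in every degree, and over every finite field, the distribution of $\mu(\alpha)$ concentrates at $2$ as the height grows.

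To state the results let $k=\Fbb_q$, $A=k[T]$, $K=k(T)$ and $K_\infty=k((1/T))$. The height $\hgt(P)$ of $P\in A[X]$ is the largest degree of a coefficient. An algebraic $\alpha\in K_\infty$ has a primitive minimal polynomial $f_\alpha\in A[X]$, and we put $\hgt(\alpha)=\hgt(f_\alpha)$. The set
\[\Acal_d(h)=\{\alpha\in K_\infty\mid [K(\alpha):K]=d,\ \hgt(\alpha)\leq h\}\]
has $\asymp q^{(d+1)h}$ elements for large $h$ (Lemma \ref{count}). Let $w_n(\alpha)$ be the supremum of all $w$ such that
\[-\infty<\deg P(\alpha)\leq -w\hgt(P)\]
for infinitely many $P\in A[X]$ of degree $\leq n$ in $X$. Let $\lambda_n(\alpha)$ be the supremum of all $\lambda$ such that
\[\max_{1\leq j\leq n}\deg(y_0\alpha^j-y_j)\leq-\lambda\deg y_0\]
for infinitely many $(y_0,\dots,y_n)\in A^{n+1}$ with $y_0\neq0$. Then $\mu=w_1+1$. For $n<d$ Dirichlet's principle gives $w_n(\alpha)\geq n$ and $\lambda_n(\alpha)\geq 1/n$. For real algebraic numbers the analogous inequalities are equalities, by Schmidt's subspace theorem.

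\begin{theo}\label{main}
Let $1\leq n<d$ and $\eps>0$. There is $c=c(n,\eps)>0$ such that all $\alpha\in\Acal_d(h)$, apart from a proportion $O_{q,d,\eps}(q^{-ch})$, satisfy
\[w_n(\alpha)\leq n+\eps\qquad\text{and}\qquad\lambda_n(\alpha)\leq \tfrac1n+\eps.\]
\end{theo}

The case $n=1$ reads as follows.

\begin{cor}
For every $q$, every $d\geq2$ and every $\eps>0$, the proportion of $\alpha\in\Acal_d(h)$ with $\mu(\alpha)\leq2+\eps$ tends to $1$ as $h\to\infty$.
\end{cor}

The constants $n$, $1/n$ and $2$ are optimal. The exceptional set depends on $\eps$, and we do not prove that the equality $\mu(\alpha)=2$ holds on a set of density one. We do obtain equality under a congruence condition.

\begin{theo}\label{exact}
Let $n\geq 1$ and let $\alpha\in K_\infty$ have degree $d$ divisible by $n+1$. Suppose that, modulo some prime of $A$, the polynomial $f_\alpha$ is a nonzero constant times the $d/(n+1)$-th power of a separable polynomial of degree $n+1$. Then $w_n(\alpha)=n$ and $\lambda_n(\alpha)=1/n$. For each such $d$, these $\alpha$ have positive lower density in $\Acal_d(h)$ as $h\to\infty$.
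\end{theo}

The proof of Theorem \ref{main} has two parts. In Section 3 we show that most $\alpha\in\Acal_d(h)$ have no unusually good approximation up to height $Mh$, for any fixed $M$. For this we move $f_\alpha$ in a pencil and specialize Pad\'e approximants that depend on the parameter, in the spirit of the hypergeometric method of Thue and Siegel. In Section 4 we show that this finite range controls all larger heights. The reason is that Frobenius multiplies all degrees by $q$, up to an error linear in $h$. For hyperquadratic series, moving approximations by Frobenius is the method of \cite{Voloch} and \cite{deMathan}. To treat arbitrary series we use spaces of polynomials in the conjugates of $\alpha$ whose dimensions grow slowly. This device is due to Steinmetz \cite{Steinmetz}, and Wang \cite{Wang} applied it to Roth's theorem for function fields of characteristic $0$.

\section{Notations}

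We fix $1\leq n<d$ and put $r=n+1$ and $z=1/T$. The degree extends uniquely from $K_\infty=k((z))$ to an algebraic closure $\bar K_\infty$, with $-\deg$ a valuation. The height of a polynomial over $\bar K_\infty$ is again the largest degree of a coefficient.

Let $K^s\subset\bar K_\infty$ be the separable closure of $K$. It contains all algebraic elements of $K_\infty$, because $K_\infty/K$ is separable. Put $G=\Gal(K^s/K)$ and let $\Ocal$ be the integral closure of $A$ in $K^s$. Taking norms shows that
\begin{equation}\label{norm}
\text{every nonzero element of $\Ocal$ has a conjugate of degree $\geq0$.}
\end{equation}

For an additive group $U$ we write $U[X]_n\cong U^r$ for the polynomials of degree $\leq n$ with coefficients in $U$. Given $\xi\in K_\infty$, a real number $s\geq0$ and $P\in K^s[X]_n$, set
\[e_s(P)=\max_{\sigma\in G}\ \max\bigl\{\hgt(\sigma P)-s,\ \deg\,(\sigma P)(\xi)+ns\bigr\}.\]
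Define
\[\delta_\xi(s)=\inf\ \max_{0\leq j\leq n}e_s(P_j),\qquad \rho(\xi)=\limsup_{s\to\infty}\frac{\delta_\xi(s)}{s},\]
where the infimum runs over all $P_0,\dots,P_n\in\Ocal[X]_n$ that are linearly independent over $K^s$. The function $\delta_\xi$ is an absolute version of the last minimum in the parametric geometry of numbers of Schmidt and Summerer; compare \cite{RW}.

\begin{prop}\label{delta}
Let $\xi\in K_\infty$.\\
{\rm (i)} One has $\delta_\xi(s)\geq0$, and $e_s(P)\geq-n\delta_\xi(s)$ for all nonzero $P\in\Ocal[X]_n$.\\
{\rm (ii)} One has $|\delta_\xi(s)-\delta_\xi(s')|\leq n|s-s'|$.\\
{\rm (iii)} If $u,u'\in A$ have degree $\leq H$ and $u\neq0$, then $|\delta_{u\xi+u'}(s)-\delta_\xi(s)|\leq nH$. If $\xi\neq0$, then $\rho(1/\xi)=\rho(\xi)$.\\
{\rm (iv)} The function $\delta_\xi$ is unchanged if $k$ is replaced by a finite extension.
\end{prop}
\begin{proof}
(i) Let $P_0,\dots,P_n\in\Ocal[X]_n$ be independent and let $\Delta\neq0$ be the determinant of their coefficients. In computing $\sigma\Delta$ we may replace the column of constant terms by the column of values $(\sigma P_j)(\xi)$. Hence $\deg\sigma\Delta\leq\sum_je_s(P_j)$ for all $\sigma$, and this sum is $\geq0$ by \eqref{norm}. So $\delta_\xi(s)\geq0$. A nonzero $P$ is independent of a suitable $n$ of the $P_j$, which gives the second claim.

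(ii) Each $e_s(P)$ with $P\neq 0$ is an $n$-Lipschitz function of $s$.

(iii) The linear bijections $P\mapsto P(uX+u')$ and $P\mapsto u^nP((X-u')/u)$ preserve $\Ocal[X]_n$ and commute with $G$. They pass between $u\xi+u'$ and $\xi$, in the two directions, and raise $e_s$ by at most $nH$. Likewise $P\mapsto X^nP(1/X)$ shows that $|\delta_{1/\xi}-\delta_\xi|\leq n|\deg\xi|$.

(iv) The decomposition group $G_\infty\subset G$ preserves the degree and fixes $\xi$. So the term indexed by $\sigma$ in $e_s(P)$ depends only on $G_\infty\sigma$. For a finite extension $k'/k$ we have $G=G_\infty\cdot\Gal(K^s/k'(T))$, and $\Ocal$ does not change.
\end{proof}

The exponents are bounded in terms of $\rho$.

\begin{prop}\label{exponents}
If $\rho=\rho(\xi)<1/n$, then
\[w_n(\xi)\leq\frac{n(1+\rho)}{1-n\rho}\qquad\text{and}\qquad\lambda_n(\xi)\leq\frac{1+\rho}{n-\rho}.\]
\end{prop}
\begin{proof}
Fix $\eta$ with $\rho<\eta<1/n$, so that $\delta_\xi(s)\leq\eta s$ for large $s$. As $k$ is finite, only solutions of large height matter.

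Let $P\in A[X]_n$ have large height $H$ and put $s=(H+1)/(1-n\eta)$. Then $H-s<-n\eta s\leq e_s(P)$. Therefore $\deg P(\xi)\geq-n(1+\eta)s$, and $w_n(\xi)\leq n(1+\eta)/(1-n\eta)$.

Next let $(y_0,\dots,y_n)$ be a solution for the exponent $\lambda>0$ with $H=\deg y_0$ large, and put $s=(1+\lambda)H/r$. Among $r$ independent elements of $\Ocal[X]_n$ there is one, say $P=\sum p_jX^j$, with $\sum p_jy_j\neq0$. For every $\sigma$ the element
\[\sigma\Bigl(\sum p_jy_j\Bigr)=y_0\,(\sigma P)(\xi)-\sum_{j\geq1}\sigma(p_j)(y_0\xi^j-y_j)\]
has degree at most $e_s(P)+(1-n\lambda)H/r$. By \eqref{norm} we get $\eta(1+\lambda)+1-n\lambda\geq0$, that is, $\lambda\leq(1+\eta)/(n-\eta)$. Now let $\eta$ tend to $\rho$.
\end{proof}

For an integer $h\geq1$ let $\Pcal_h$ be the set of $f\in A[X]$ with $\deg_Xf\leq d$ and $\hgt(f)\leq h$. It has $q^{(d+1)(h+1)}$ elements, and $|\Acal_d(h)|\leq d\,|\Pcal_h|$.

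\begin{lem}\label{count}
Let $\bar f\in k[X]$ have degree $d$. For $h\geq3$ there are $\gg_{q,d}|\Pcal_h|$ elements $\alpha\in\Acal_d(h)$ such that $f_\alpha \bmod T$ is a nonzero constant times $\bar f$.
\end{lem}
\begin{proof}
Consider the $f\in\Pcal_h$ with
\[f\equiv\bar f\bmod T,\qquad f\equiv X^d+T+1\bmod (T+1)^2,\qquad z^hf\equiv X\bmod z.\]
They form a proportion $q^{-4(d+1)}$ of $\Pcal_h$. Each is irreducible of degree $d$ over $K$ by Eisenstein's criterion, and has a root $\alpha\in K_\infty$ by Hensel's lemma. So $f=uf_\alpha$ with $u\in A$ prime to $T$.

The nonzero elements of $\Pcal_h$ with content of degree $\geq j$ form a proportion at most $\sum_{i\geq j}q^iq^{-(d+1)i}\leq2q^{-dj}$. Fix $j$ so that this is at most $\frac12q^{-4(d+1)}$ and discard them. Each $\alpha$ arises from at most $q^j$ of the remaining $f$.
\end{proof}

\section{Some lemmas on small polynomials}

We begin with a criterion for the existence of $r$ independent small vectors. It will be used in this section and in the next. By a \emph{norm} on a $K$-vector space we mean a function $e$ with values in $\R\cup\{-\infty\}$ such that $e(v+v')\leq\max\{e(v),e(v')\}$ and $e(av)=\deg a+e(v)$ for $a\in K$.

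\begin{lem}\label{rank}
Let $B$ be an integral domain containing $K$, and let $U\subset B$ be a $K$-subspace of finite dimension $u$. Let $e$ be a norm on $U^r$ and let $\Lambda\subset U^r$ be a $k$-subspace. Put $Z_t=\{v\in\Lambda\mid e(v)\leq t\}$. Suppose that $t$ and $j\geq0$ are integers with
\[Z_{t-j}=0\qquad\text{and}\qquad\dim_kZ_t>nuj.\]
Then $Z_t$ contains $r$ vectors whose determinant in $B$ is nonzero.
\end{lem}
\begin{proof}
Suppose not. Then the span of $Z_t$ over the fraction field of $B$ has dimension $\leq n$, so the projection onto some $n$ coordinates is injective on it. Hence the $K$-span of $Z_t$ has dimension $\leq nu$.

Let $t'\leq t$. Any $nu+1$ vectors $v_i\in Z_{t'}$ satisfy a relation $\sum a_i(z)v_i=0$ with $a_i\in k[z]$ not all divisible by $z$. Then
\[\sum a_i(0)v_i=-\sum\bigl(a_i(z)-a_i(0)\bigr)v_i\in Z_{t'-1}.\]
Thus $\dim_kZ_{t'}/Z_{t'-1}\leq nu$. Summing over $t-j<t'\leq t$ gives $\dim_kZ_t\leq nuj$, a contradiction.
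\end{proof}

\begin{prop}\label{pencil}
Let $Y\in k[[z,y]]$ have no constant term, and suppose that $\phi=Y(0,y)$ satisfies $u\phi+y(1+\phi^r)=0$ for some $u\in k^\times$. Let $b,s\geq1$ be integers and $0<\eta\leq1$. Then for all $x_0\in A$ of degree $\leq\eta^2b/(2r^2)$, with at most $r^3s/(\eta b)$ exceptions, the series $\xi=Y(z,x_0z^b)$ satisfies
\[\delta_\xi(s)\leq2\eta s+nb.\]
\end{prop}
\begin{proof}
Let $x$ be an indeterminate and put $\widetilde Y=Y(z,xz^b)\in k[x][[z]]$. On $k[x]((z))$ we set $\deg=-\ord_z$, so that $x$ counts as a constant. Put $D=\lceil r^2s/(\eta b)\rceil$. Let $U\subset K[x]$ be the space of polynomials of degree $<D$ in $x$, and let $\Lambda=(U\cap A[x])[X]_n$. On $U[X]_n$ we use the norm
\[e(P)=\max\{\hgt(P)-s,\ \deg P(\widetilde Y)+ns\}.\]
For an integer $t$ and $N=s+t$, an element $P\in\Lambda$ lies in $Z_t$ if and only if
\begin{equation}\label{conditions}
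\hgt(P)\leq N\qquad\text{and}\qquad z^NP(\widetilde Y)\equiv0\bmod z^{rs}.
\end{equation}
If $\hgt(P)\leq N$, then
\begin{equation}\label{expansion}
z^NP(\widetilde Y)=\sum_{i\geq0}c_i(x)z^i\qquad\text{with}\quad\deg_xc_i\leq D-1+i/b.
\end{equation}

We first show that $Z_{-b}=0$. Let $P\neq0$ satisfy \eqref{conditions}. The coefficients of $z^NP$ lie in $k[x,z]$ and have degree $\leq N$ in $z$. Give $z$ the weight $1$ and $x$ the weight $-b$, so that $y=xz^b$ has weight $0$. The part of lowest weight of $z^NP$ has the form
\[x^{i_0}z^{j_0}\sum_{j=0}^n\pi_j(y)X^j,\]
where $j_0\geq0$ and the $\pi_j\in k[y]$ are not all zero. If $m$ is their largest degree, then $j_0+bm\leq N$.

All monomials of $\widetilde Y$ have weight $\geq0$, and its part of weight $0$ is $\phi(y)$. Taking the part of lowest weight in \eqref{conditions} therefore gives
\[j_0+b\,\ord_y\sum\pi_j(y)\phi^j\geq rs.\]
Since $y=-u\phi/(1+\phi^r)$, the field $k(\phi)$ has degree $r$ over $k(y)$, and the sum is not zero. Its product with $(1+\phi^r)^m$ is a polynomial in $\phi$ of degree $\leq rm+n$. As $\ord_y\phi=1$, the sum has order $\leq rm+n$. We obtain
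\[rs\leq j_0+b(rm+n)\leq rN+nb.\]
Thus $t\geq-nb/r>-b$, as claimed.

Now take $t=nb+\lfloor\eta s\rfloor$. By \eqref{expansion}, the congruence in \eqref{conditions} imposes at most $rs(D+rs/b)$ linear conditions on a $k$-space of dimension $rD(N+1)$. Since $r^2s^2/b\leq\eta sD$, we find
\[\dim_kZ_t\geq rD(t+1)-\eta sD>nD(t+b).\]
By Lemma \ref{rank} there are $P_0,\dots,P_n\in Z_t$ whose determinant $\Delta\in A[x]$ is nonzero. It has at most $r(D-1)\leq r^3s/(\eta b)$ roots.

Let $x_0\in A$ have degree $\leq\beta:=\eta^2b/(2r^2)$, with $\Delta(x_0)\neq0$. As $\beta<b$, we may substitute $x_0$ for $x$ in $\widetilde Y$ and in \eqref{expansion}. The $P_j$ become independent elements of $A[X]_n$ of height $\leq N+\beta(D-1)$. Only terms with $i\geq rs$ occur in \eqref{expansion}, and each acquires order at least
\[i-\beta(D-1+i/b)\geq rs-\beta(D-1+rs/b).\]
Hence
\[\delta_\xi(s)\leq t+\beta(D-1+rs/b)\leq nb+\eta s+\beta\,\frac{2r^2s}{\eta b}=nb+2\eta s.\qedhere\]
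\end{proof}

\begin{cor}\label{window}
Let $0<\eta\leq1$, let $M\geq1$ be an integer and put $c=\eta^2/(4r^2)$. All $\alpha\in\Acal_d(h)\cap k[[z]]$, with $O_{q,d,\eta,M}(q^{-ch}|\Pcal_h|)$ exceptions, satisfy
\begin{equation}\label{flat}
\delta_\alpha(s)\leq2\eta s+3rh\qquad\text{for all}\ 0\leq s\leq Mh.
\end{equation}
\end{cor}
\begin{proof}
Put $\nu=\lfloor h/(2r+4)\rfloor$. We may assume $\nu\geq1$. For $f\in\Pcal_h$ write $F=z^hf\in k[z][X]$, and let $F'$ be its derivative in $X$.

For fixed $a\in k[z]/z^\nu$, the linear map $f\mapsto(F(a),F'(a))$ from $\Pcal_h$ to $(k[z]/z^\nu)^2$ is surjective. So at most $q^{\nu}q^{-2\nu}|\Pcal_h|$ polynomials $f$ have a root $\alpha\in k[[z]]$ with $\ord_zF'(\alpha)\geq\nu$. As $c\leq1/(2r+4)$, we may discard the $\alpha$ for which this happens with $f=f_\alpha$.

For $a\in k[z]$ of degree $\leq\nu$ in $z$ and $0\leq\kappa<\nu$, let
\[\Pcal(a,\kappa)=\{f\in\Pcal_h\mid \ord_zF(a)>\kappa+\nu,\ \ord_zF'(a)=\kappa\}.\]
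For $f$ in this set Taylor's formula gives
\begin{equation}\label{taylor}
F(a+z^\nu Y)=z^{\kappa+\nu}\bigl(uY+zE(z,Y)\bigr)
\end{equation}
with $u\in k^\times$ and $E\in k[z,Y]$. By Hensel's lemma $f$ has a unique root $\alpha(f)\equiv a\bmod z^{\nu+1}$. Different $a$ give different roots, so
\begin{equation}\label{sum}
\sum_{a,\kappa}|\Pcal(a,\kappa)|\leq d\,|\Pcal_h|.
\end{equation}
Every $\alpha$ that was not discarded is of the form $\alpha(f)$. Indeed, take $f=f_\alpha$, $\kappa=\ord_zF'(\alpha)$ and $a\equiv\alpha\bmod z^{\nu+1}$.

Fix $(a,\kappa)$ and put
\[g=1+(T^\nu X-T^\nu a)^r\in A[X].\]
It has degree $r\leq d$ in $X$ and height $\leq r\nu$. If $x_0\in A$ has degree $\leq ch$, then $z^hx_0g\equiv0\bmod z^{2\nu}$. Membership in $\Pcal(a,\kappa)$ depends only on $F\bmod z^{2\nu}$. So the additive group of these $x_0$, which has more than $q^{ch}$ elements, acts freely on $\Pcal(a,\kappa)$ by $f\mapsto f+x_0g$.

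Consider the orbit of some $f$, and let $u$ and $E$ be as in \eqref{taylor}. There is a unique $Y\in k[[z,y]]$ without constant term such that
\[uY+zE(z,Y)+y(1+Y^r)=0.\]
It satisfies the hypothesis of Proposition \ref{pencil}. With $b=h-\kappa-\nu$ we have $h/2\leq b\leq h$ and
\[\alpha(f+x_0g)=a+z^\nu\,Y(z,x_0z^b).\]
Note that $ch\leq\eta^2b/(2r^2)$. Apply Proposition \ref{pencil} with $s=h,2h,\dots,Mh$, and then Proposition \ref{delta} (iii). For all but $2r^3M^2/\eta$ values of $x_0$, the series $\alpha=\alpha(f+x_0g)$ satisfies
\[\delta_\alpha(s)\leq2\eta s+nh+n\nu\]
at these $M$ points. By Proposition \ref{delta} (ii) it satisfies \eqref{flat}. Hence \eqref{flat} fails for a proportion $O(q^{-ch})$ of each orbit, and \eqref{sum} finishes the proof.
\end{proof}

\section{The passage to large heights}

This section is devoted to the following statement, which holds for every algebraic series. The essential point is that $M$ does not depend on $h$.

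\begin{theo}\label{propagate}
Let $0<\eta\leq1$. There is an integer $M=M(q,d,\eta)$ such that, for all $h\geq1$, every $\alpha\in\Acal_d(h)$ satisfying \eqref{flat} has $\rho(\alpha)\leq3r^2\eta$.
\end{theo}

We will introduce a larger approximation problem which maps, by each power of Frobenius, to the original one. Small powers show that the larger problem has no very small solution. It then has many independent solutions of the expected size, and large powers carry these to all heights.

Let $\alpha\in\Acal_d(h)$, let $a_d$ be the leading coefficient of $f_\alpha$, and put $\theta=a_d\alpha$. Its conjugates $\theta_1,\dots,\theta_d$ lie in $\Ocal$ and have degree $\leq h$. By Proposition \ref{delta} (iii),
\begin{equation}\label{compare}
|\delta_\theta-\delta_\alpha|\leq nh\qquad\text{and}\qquad\rho(\theta)=\rho(\alpha).
\end{equation}
From now on $e_s$ refers to $\xi=\theta$.

Let $L=K(\theta_1,\dots,\theta_d)$. We replace $k$ by the field of constants of $L$, and so $q$ by a power $q^i$ with $i\leq d!$. This does not change $\delta_\theta$, by Proposition \ref{delta} (iv). Nor does it change the degree of $\theta$ over $K$, since $K_\infty$ and $\bar k$ are linearly disjoint over $k$. Now $L/k$ is regular, and $L\otimes L$ is an integral domain. Here and below tensor products are over $k$.

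Put $\Gamma=\Gal(L/K)$, $m=|\Gamma|$ and $\Ocal_L=\Ocal\cap L$. Let $S_D\subset\Ocal_L$ be the $k$-span of the monomials of total degree $\leq D$ in $\theta_1,\dots,\theta_d$. It is stable under $\Gamma$, and its elements have degree $\leq Dh$. Its dimension $R_D$ lies between $1$ and $(D+1)^d$. So there is $D_0=D_0(d,\eta)$ such that
\begin{equation}\label{slow}
R_{D+n}\leq(1+\eta)R_D
\end{equation}
for some $D\leq D_0$. We fix such a $D$ and write $R=R_D$.

We regard $L\otimes L$ as a $K$-algebra through the second factor and let $\Gamma$ act on both factors. If $v=\sum a_i\otimes b_i$ with the $a_i$ linearly independent over $k$, we put $\deg v=\max\deg b_i$. This does not depend on the presentation. It defines the height of a polynomial over $L\otimes L$, and the norm
\[\tilde e_s(\Xi)=\max_{\sigma\in\Gamma}\ \max\bigl\{\hgt(\sigma\Xi)-s,\ \deg\,(\sigma\Xi)(\theta\otimes1)+ns\bigr\}\]
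on $(L\otimes L)[X]_n$. Put
\[\Lambda=(S_D\otimes\Ocal_L)[X]_n.\]
For a power $Q$ of $q$ consider the $\Gamma$-equivariant ring homomorphism
\[\Phi_Q:L\otimes L\longrightarrow L,\qquad a\otimes b\longmapsto ab^Q.\]
We apply it to polynomials coefficientwise.

\begin{lem}\label{frob}
{\rm (i)} If $\Xi\in\Lambda$, then $\Phi_Q\Xi\in\Ocal[X]_n$ and
\[e_{Qs}(\Phi_Q\Xi)\leq Q\,\tilde e_s(\Xi)+(D+n)h.\]
{\rm (ii)} If $0\neq v\in S_D\otimes L$, then $\Phi_Q(v)\neq0$ for some $Q\in\{1,q,\dots,q^{R-1}\}$.\\
{\rm (iii)} If $0\neq v\in L\otimes L$, then $\Phi_Q(v)\neq0$ for all large $Q$.
\end{lem}
\begin{proof}
(i) For $v\in S_{D+n}\otimes L$ we have $\deg\Phi_Q(v)\leq Q\deg v+(D+n)h$. Apply this to the coefficients of $\sigma\Xi$ and to $(\sigma\Xi)(\theta\otimes1)$. The image of the latter is $(\sigma\Phi_Q\Xi)(\theta)$.

(ii) Write $v=\sum_{i=1}^Ra_i\otimes b_i$ with $(a_i)$ a basis of $S_D$. Suppose that $\sum_ia_ib_i^{q^j}=0$ for $0\leq j<R$. Raising the $j$-th equation to the power $q^{R-1-j}$ gives
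\[\sum_ia_i^{q^l}\,b_i^{q^{R-1}}=0\qquad(0\leq l<R).\]
The Moore matrix $(a_i^{q^l})$ is invertible, because the $a_i$ are independent over $\Fbb_q$; see \cite[1.3]{Goss}. So all $b_i$ vanish, a contradiction.

(iii) It suffices to show that finitely many $k$-independent elements $a_i\in L$ are independent over $L^Q$ for large $Q$. The dimension of their span over $L^Q$ does not decrease with $Q$, so it is constant for $Q\geq Q_0$. A maximal $L^{Q_0}$-independent subset is then a maximal $L^Q$-independent subset for all $Q\geq Q_0$. The coefficients expressing any other $a_i$ in terms of it are unique, so they lie in $\bigcap_QL^Q=k$. Hence there is no other $a_i$.
\end{proof}

\begin{prop}\label{mainstep}
Let $s_0$ be an integer with $\eta s_0\geq rd^2h$. Suppose that
\begin{equation}\label{nosmall}
\tilde e_s(\Xi)\geq-(2n+1)\eta s
\end{equation}
for all nonzero $\Xi\in\Lambda$ and all integers $s\in[s_0,qs_0]$. Then $\rho(\alpha)\leq3r^2\eta$.
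\end{prop}
\begin{proof}
Fix such an $s$. We apply Lemma \ref{rank} to $\Lambda$ and $\tilde e_s$, with $B=L\otimes L$ and $U=S_D\otimes L$. Here $u=Rm$. Put
\[t=\lfloor2r^2\eta s\rfloor,\qquad t'=\lfloor(2n+1)\eta s\rfloor+1,\qquad N=s+t.\]
By hypothesis $Z_{-t'}=0$. We need a lower bound for $\dim_kZ_t$.

Let $W\subset\Ocal_L$ be the space of elements all of whose conjugates have degree $\leq N$. The field $L$ has a $K$-basis of monomials in the $\theta_i$ with all exponents $<d$. Their conjugates have degree $\leq d^2h$, so $\dim_kW\geq m(N-d^2h)$. An element $\Xi\in(S_D\otimes W)[X]_n$ lies in $Z_t$ if and only if, for every $\sigma\in\Gamma$, the image of $(\sigma\Xi)(\theta\otimes1)$ in
\begin{equation}\label{target}
S_{D+n}\otimes\frac{\{b\in L\mid\deg b\leq N\}}{\{b\in L\mid\deg b\leq N-rs\}}
\end{equation}
is zero.

The decomposition group $\Gamma_\infty\subset\Gamma$ fixes $\theta$ and preserves the degree on $L\otimes L$. So this condition depends only on the coset $\Gamma_\infty\sigma$. The local degree of $L/K$ at infinity is $|\Gamma_\infty|$, so \eqref{target} has dimension $R_{D+n}\,rs\,|\Gamma_\infty|$. Altogether there are at most $R_{D+n}\,rsm$ linear conditions. By \eqref{slow},
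\[\dim_kZ_t\geq rRm(N-d^2h)-(1+\eta)Rrsm=rRm\,(t-d^2h-\eta s).\]
This exceeds $nRm(t+t')$ provided that $t>rd^2h+r\eta s+nt'$. The right hand side is at most $rd^2h+n+(2n^2+2n+1)\eta s$, whereas $t>(2n^2+4n+2)\eta s-1$. The required inequality follows from $\eta s\geq rd^2h$.

Lemma \ref{rank} now gives $\Xi_0,\dots,\Xi_n\in Z_t$ with nonzero determinant. By Lemma \ref{frob} (iii) the polynomials $\Phi_Q\Xi_j$ are independent for all large $Q$. By Lemma \ref{frob} (i),
\[\delta_\theta(Qs)\leq2r^2\eta\,Qs+(D+n)h.\]
For large $Q$ this holds for all the finitely many $s$ at once.

Every large real number $s'$ lies in an interval $[Qs,Q(s+1)]$ with $s$ as above and $Q$ large. Moreover $nQ\leq ns'/s_0\leq\eta s'$. So Proposition \ref{delta} (ii) yields
\[\delta_\theta(s')\leq(2r^2+1)\eta s'+(D+n)h,\]
and the claim follows from \eqref{compare}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{propagate}]
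Let $q_0$ be the order of the original constant field, so that $q\leq q_0^{d!}$. Put
\[M_0=\bigl\lceil(4d^2+D_0+d+d^3)/\eta\bigr\rceil,\qquad M=q_0^{\,d!\,(D_0+1)^d}M_0,\qquad s_0=M_0h.\]
Then $\eta s_0\geq rd^2h$, and it remains to verify \eqref{nosmall}.

Let $s\in[s_0,qs_0]$ and $0\neq\Xi\in\Lambda$. By Lemma \ref{frob} (ii) there is $Q\leq q^{R-1}$ with $\Phi_Q\Xi\neq0$. Since $Qs\leq q^Rs_0\leq Mh$, the inequalities \eqref{flat} and \eqref{compare} give $\delta_\theta(Qs)\leq2\eta Qs+4rh$. Proposition \ref{delta} (i) and Lemma \ref{frob} (i) imply
\[-n(2\eta Qs+4rh)\leq e_{Qs}(\Phi_Q\Xi)\leq Q\,\tilde e_s(\Xi)+(D+n)h.\]
Dividing by $Q\geq1$ we find
\[\tilde e_s(\Xi)\geq-2n\eta s-(4nr+D+n)h\geq-(2n+1)\eta s.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{exponents} there is $\eta=\eta(n,\eps)\in(0,1]$ such that $\rho(\alpha)\leq3r^2\eta$ implies both inequalities of the theorem. Choose $M$ by Theorem \ref{propagate} and apply Corollary \ref{window}. It follows that only $O(q^{-ch}|\Pcal_h|)$ elements of $\Acal_d(h)\cap k[[z]]$ have $\rho(\alpha)>3r^2\eta$, where $c=\eta^2/(4r^2)$.

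Inversion preserves $\Acal_d(h)$ and $\rho$, and one of $\alpha$ and $1/\alpha$ lies in $k[[z]]$. So the same bound holds for all of $\Acal_d(h)$. Finally $|\Acal_d(h)|\gg|\Pcal_h|$ by Lemma \ref{count}.
\end{proof}

\section{Application to exact exponents}

Under the congruence condition of Theorem \ref{exact}, the hypothesis of Proposition \ref{mainstep} can be checked directly, for every $\eta$. We keep the notation of Section 4.

\begin{proof}[Proof of Theorem \ref{exact}]
Let $\mathfrak p$ be a prime of $\Ocal_L$ above the given prime of $A$, with residue field $\ell$. The leading coefficient of $f_\alpha$ is a unit at $\mathfrak p$. So the residues of $\theta_1,\dots,\theta_d$ take exactly $r$ values in $\ell$, each of them $d/r$ times.

We claim that $\tilde e_s(\Xi)\geq0$ for all $s\geq 0$ and all nonzero $\Xi\in(L\otimes\Ocal_L)[X]_n$. Put
\[V=\{b\in\Ocal_L\mid\deg\sigma b<s\ \text{for all}\ \sigma\in\Gamma\},\qquad V_\sigma=\{b\in V\mid\deg\sigma b<-ns\}.\]
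These are finite-dimensional $k$-spaces. The inequality $\tilde e_s(\Xi)<0$ means that
\[\Xi\in(L\otimes V)[X]_n\qquad\text{and}\qquad\Xi(\sigma^{-1}\theta\otimes1)\in L\otimes V_\sigma\quad\text{for all}\ \sigma\in\Gamma.\]
With $L$ acting through the first factor, this is a homogeneous system of linear equations with coefficients in $k[\theta_1,\dots,\theta_d]$. If it has a nonzero solution, then so does its reduction modulo $\mathfrak p$. Let $\bar\Xi\in(\ell\otimes V)[X]_n$ be such a solution.

The ring $\ell\otimes L$ is a field and $\bar\Xi$ has degree $<r$. Hence $v=\bar\Xi(\gamma\otimes1)$ is nonzero for one of the $r$ residues $\gamma$. The product $\prod_{\sigma\in\Gamma}(1\otimes\sigma)v$ is then a nonzero element of $\ell\otimes A=\ell[T]$.

We measure degrees on $\ell\otimes L$ in the second factor, as before. The degree of a product is at most the sum of the degrees, and on $\ell[T]$ this is the usual degree. Each factor $(1\otimes\sigma)v$ has degree $<s$. For the $m/r$ elements $\sigma$ with $\sigma^{-1}\theta\equiv\gamma\bmod\mathfrak p$ it has degree $<-ns$. So the product has degree less than
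\[\frac{nm}{r}\,s-\frac mr\,ns=0.\]
This is impossible, and the claim follows.

Thus \eqref{nosmall} holds for every $\eta$ and every $s_0$. Proposition \ref{mainstep} gives $\rho(\alpha)=0$. By Proposition \ref{exponents} and Dirichlet's principle, $w_n(\alpha)=n$ and $\lambda_n(\alpha)=1/n$.

For the statement on density, apply Lemma \ref{count} over the original constant field, with $\bar f$ the $d/r$-th power of an irreducible polynomial of degree $r$.
\end{proof}

\begin{rem}
Over $\Fbb_3$ the polynomial $X^4+X^2-TX+1$ is congruent to $(X^2-1)^2$ modulo $T$. So its root in $K_\infty$ has exponent $2$. For this particular series the result was obtained in \cite{Lasj} from an explicit continued fraction expansion.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Adam} B. Adamczewski, \emph{The many faces of the Kempner number}, J. Integer Seq. 16 (2013), Article 13.2.15.

\bibitem{Goss} D. Goss, \emph{Basic structures of function field arithmetic}, Springer, 1996.

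\bibitem{KTV} M. Kim, D. S. Thakur, J. F. Voloch, \emph{Diophantine approximation and deformation}, Bull. Soc. Math. France 128 (2000), 585--598.

\bibitem{Lasj} A. Lasjaunias, \emph{Diophantine approximation and continued fraction expansions of algebraic power series in positive characteristic}, J. Number Theory 65 (1997), 206--225.

\bibitem{LdM} A. Lasjaunias, B. de Mathan, \emph{Thue's theorem in positive characteristic}, J. reine angew. Math. 473 (1996), 195--206.

\bibitem{Mahler} K. Mahler, \emph{On a theorem of Liouville in fields of positive characteristic}, Canad. J. Math. 1 (1949), 397--400.

\bibitem{deMathan} B. de Mathan, \emph{Approximation exponents for algebraic functions in positive characteristic}, Acta Arith. 60 (1992), 359--370.

\bibitem{Osgood} C. F. Osgood, \emph{Effective bounds on the ``diophantine approximation'' of algebraic functions over fields of arbitrary characteristic and applications to differential equations}, Indag. Math. 37 (1975), 105--119.

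\bibitem{RW} D. Roy, M. Waldschmidt, \emph{Parametric geometry of numbers in function fields}, Mathematika 63 (2017), 1114--1135.

\bibitem{Schmidt} W. M. Schmidt, \emph{On continued fractions and Diophantine approximation in power series fields}, Acta Arith. 95 (2000), 139--166.

\bibitem{Steinmetz} N. Steinmetz, \emph{Eine Verallgemeinerung des zweiten Nevanlinnaschen Hauptsatzes}, J. reine angew. Math. 368 (1986), 134--141.

\bibitem{Thakur} D. S. Thakur, \emph{Diophantine approximation exponents and continued fractions for algebraic power series}, J. Number Theory 79 (1999), 284--291.

\bibitem{Voloch} J. F. Voloch, \emph{Diophantine approximation in positive characteristic}, Period. Math. Hungar. 19 (1988), 217--225.

\bibitem{Wang} J. T.-Y. Wang, \emph{An effective Roth's theorem for function fields}, Rocky Mountain J. Math. 26 (1996), 1225--1234.

\end{thebibliography}

\end{document}
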